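\documentclass[a4paper,10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Av}{\operatorname{Av}}
\newcommand{\dv}{\operatorname{div}_{\nu}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ub}{\bar u}
\newcommand{\at}{\tilde a}

\title{Non-spherical star bodies whose central sections\\ have constant perimeter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study whether an origin-symmetric star body in $\R^3$ must be a ball when all its central plane sections have the same perimeter. This is the constant case, for star bodies, of a problem in Gardner's book on geometric tomography. The answer was known to be positive for $C^1$ bodies of revolution. We show that it is negative for general $C^1$ bodies. In every dimension $n\geq3$ and for every $\alpha<1/(2n+1)$, we construct non-spherical star bodies, arbitrarily $C^{1,\alpha}$-close to the ball, whose central hyperplane sections all have the same surface area. More generally, every smooth symmetric star body near the ball shares its section data with infinitely many others. We also prove that these data do determine the body within a $C^2$-neighborhood of the ball. The examples, which are not convex, come from a convex integration scheme for a nonlocal equation.
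\end{abstract}

\noindent{\small {\it 2020 MSC}: 52A30, 52A38, 44A12.}

\tableofcontents

\section{Introduction}

\subsection{Motivation and literature}

Let $n\geq 3$ and let $\Sp$ be the unit sphere of $\R^n$. A star body is a set $K=\{rx:\ x\in\Sp,\ 0\leq r\leq\rho_K(x)\}$ whose radial function $\rho_K$ is positive and continuous. It is called symmetric if $\rho_K$ is even, and of class $C^{k,\alpha}$ if $\rho_K$ is. For $K$ of class $C^1$ we set
\[
\sigma_K(\nu)=\mathcal H^{n-2}(\partial K\cap\nu^\perp),\qquad \nu\in\Sp .
\]
For $n=3$ this is the perimeter of the section $K\cap\nu^\perp$. The question we address is:

\medskip
{\it if $K$ is a symmetric star body of class $C^1$ and $\sigma_K$ is constant, must $K$ be a ball?}
\medskip

\noindent{\bf Where the question comes from:}

By a classical theorem of Minkowski and Funk, a symmetric star body is determined by the \emph{volumes} of its central sections \cite{Funk,Gardner}. The problem is linear in $\rho_K^{n-1}$, and neither convexity nor smoothness plays a role. Problem 7.6 in \cite{Gardner} asks whether, in $\R^3$, areas can be replaced by perimeters. This problem is nonlinear, since $\sigma_K$ involves the gradient of $\rho_K$. It has been studied both for convex bodies and for star bodies of class $C^1$, and comparison with the ball is its first case.

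\medskip
\noindent{\bf Known results:}

The earlier results that we know all point towards uniqueness (we follow the account in \cite{Yaskin}).
\begin{itemize}
\item Howard, Nazarov, Ryabogin and Zvavitch \cite{HNRZ} proved uniqueness among $C^1$ star bodies of revolution.
\item Rusu \cite{Rusu} proved an infinitesimal version, for analytic one-parameter deformations of the ball.
\item Yaskin \cite{Yaskin} proved uniqueness among symmetric convex polytopes.
\end{itemize}

\subsection{Convex integration approach}

Write $\rho_K=e^u$. Up to a constant factor, and to second order in $u$, the perimeter of a section of $K\subset\R^3$ is the mean of
\[
1+u+\tfrac12u^2+\tfrac12(u')^2
\]
over a great circle, where $u'$ is the derivative along the circle. The linear term is injective on even functions, and it dominates when $u$ is small in $C^2$. When $u$ is only small in $C^1$, the term $(u')^2$ may be as large as $u$. One can then try to shrink the ball, and to recover the lost length by wrinkling its surface. The difficulty is to recover it \emph{exactly}, on all great circles at once, with one scalar function.

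Adding length by fast oscillations is the idea of Nash \cite{Nash} and Kuiper \cite{Kuiper}. We use it in the H\"older form of Conti, De Lellis and Sz\'ekelyhidi \cite{CDS}, from which we take the mollification step, the quadratic commutator estimate and the chain of frequencies. Oscillations of a scalar function were used in this way for the Monge--Amp\`ere equation by Lewicka and Pakzad \cite{LP}, and Schauder estimates were brought into that scheme by Cao and Sz\'ekelyhidi \cite{CS}. Absorbing nonlinear errors into the choice of the amplitudes goes back to K\"all\'en \cite{Kallen}.

These results do not apply to our problem, because the lengths of the sections are not a pointwise condition on the induced metric. We have to deal with two further points:
\begin{itemize}
\item the error is a function of the hyperplane, and inverting the spherical Radon transform loses derivatives. We show that no derivative is lost on integrands that are analytic in $\nu$ (Lemma \ref{lem:T});
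\item there is no tangential unknown to cancel the oscillating errors. We remove them by integrating by parts on each great subsphere.
\end{itemize}

\subsection{Main results}

The H\"older norms $\|\cdot\|_{k+\alpha}$ on $\Sp$ are defined in Section \ref{ssect:holder}.

\medskip
\noindent{\bf 1. Constant sections:} the answer to the question above is negative in every dimension.

\begin{theorem}\label{th:ball}
Let $n\geq3$, $0<\alpha<\frac1{2n+1}$ and $\eps>0$. There is a symmetric star body $K\subset\R^n$ of class $C^{1,\alpha}$, which is not a ball, such that
\[
\|\rho_K-1\|_{1+\alpha}\leq\eps\qquad\text{and}\qquad \sigma_K(\nu)=\mathcal H^{n-2}(S^{n-2})\quad\text{for all }\nu\in\Sp .
\]
In particular, for every $\alpha<1/7$ there is a non-spherical symmetric $C^{1,\alpha}$ star body in $\R^3$ all of whose central sections have perimeter $2\pi$.
\end{theorem}

\noindent{\bf 2. Flexibility near the ball:} the same happens at every smooth body close to the ball.

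\begin{theorem}\label{th:flex}
Let $n\geq3$ and $0<\alpha<\frac1{2n+1}$. There are $\eps_0,C>0$, depending only on $n$ and $\alpha$, with the following property. Let $L$ be a symmetric star body of class $C^{2,\alpha}$ with $\|\log\rho_L\|_{1+\alpha}\leq\eps_0$. Then for every small enough $s>0$ there is a symmetric star body $K_s$ of class $C^{1,\alpha}$ such that
\[
\sigma_{K_s}=\sigma_L,\qquad \sup_{\Sp}\big|\log\rho_{K_s}-\log\rho_L+s\big|\leq Cs^2,
\]
and $\rho_{K_s}\to\rho_L$ in $C^{1,\alpha}$ as $s\to0$.
\end{theorem}

\noindent{\bf 3. Uniqueness for smooth perturbations:} the choice of the norm is essential.

\begin{theorem}\label{th:rigid}
For $n\geq3$ there is $\eps_*>0$ such that, if $K$ and $L$ are symmetric star bodies with $\|\log\rho_K\|_{C^2}\leq\eps_*$, $\|\log\rho_L\|_{C^2}\leq\eps_*$ and $\sigma_K=\sigma_L$, then $K=L$.
\end{theorem}

\noindent{\bf About the scope of these results:}
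\begin{itemize}
\item Theorem \ref{th:ball} shows that the result of \cite{HNRZ} fails without rotational symmetry, even when one of the two bodies is a ball. Theorem \ref{th:rigid} turns the infinitesimal result of \cite{Rusu} into uniqueness in a full neighborhood.
\item Our examples are not convex (Corollary \ref{cor:cons}). We settle the question for $C^1$ star bodies. For convex bodies, we prove nothing beyond Theorem \ref{th:rigid}.
\item We do not claim that the exponent $1/(2n+1)$ is optimal.
\end{itemize}

In Section \ref{sect:operator} we rewrite the problem as a nonlocal equation on the sphere. Theorem \ref{th:rigid} follows in Section \ref{sect:rigid}. Section \ref{sect:stage} contains one step of the iteration and is the core of the paper. In Section \ref{sect:counter} we prove Theorems \ref{th:flex} and \ref{th:ball}.

\section{On the section operator}\label{sect:operator}

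We set $m=n-2$ and $\Sp_\nu=\Sp\cap\nu^\perp$, and we write $\Av$ for a mean value. The spherical Radon transform is $Rg(\nu)=\Av_{\Sp_\nu}g$. It is bounded on $L^2(\Sp)$, vanishes on odd functions, and is injective on even functions of $L^2(\Sp)$, since it acts by a nonzero scalar on the spherical harmonics of each even degree (see \cite[Section 3.4]{Groemer}).

\subsection{H\"older norms}\label{ssect:holder}

The gradient $\nabla g$ of a function on $\Sp$ is viewed as an $\R^n$-valued function, and maps with vector values are differentiated componentwise. For $0<\beta<1$ and $k\geq1$ we set
\[
\|g\|_0=\sup|g|,\qquad \|g\|_\beta=\|g\|_0+\sup_{x\neq y}\frac{|g(x)-g(y)|}{|x-y|^\beta},\qquad \|g\|_{k+\beta}=\|g\|_\beta+\|\nabla g\|_{k-1+\beta}.
\]
These norms are invariant under rotations. Until the end of Section \ref{sect:stage}, $\beta$ is fixed and $C$ denotes constants depending only on $n$ and $\beta$. We use the following standard facts.

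\medskip
\noindent{\bf Products and compositions.} We have $\|gh\|_\beta\leq\|g\|_\beta\|h\|_\beta$ and
\[
\|gh\|_{1+\beta}\leq C\big(\|g\|_{1+\beta}\|h\|_\beta+\|g\|_\beta\|h\|_{1+\beta}\big).
\]
Let $\Psi(x,y)$ be smooth on the product of $\Sp$ and a closed ball centered at $0$. Let $y,y'$ be maps from $\Sp$ to this ball with $\|y\|_\beta,\|y'\|_\beta\leq1$. Then
\begin{equation}\label{eq:comp}
\|\Psi(\cdot,y)-\Psi(\cdot,y')\|_\beta\leq C\|y-y'\|_\beta,\qquad \|\Psi(\cdot,y)\|_{1+\beta}\leq C(1+\|y\|_{1+\beta}).
\end{equation}
If $\Psi$ also depends smoothly and $2\pi$-periodically on a real variable, then
\begin{equation}\label{eq:osc}
\|\Psi(x,\lambda x_j,y(x))\|_\beta\leq C\lambda^\beta\qquad\text{for }\lambda\geq1 .
\end{equation}
Here $C$ also depends on the $C^3$ norm of $\Psi$.

\medskip
\noindent{\bf Mollification.} For $0<\ell\leq1$, let $\mu_\ell$ be a standard mollifier on $SO(n)$. It is a probability measure supported within distance $\ell$ of the identity, whose density has a gradient of $L^1$ norm at most $C/\ell$. Set $g_\ell=\int g\circ Q\,d\mu_\ell(Q)$. This operation preserves evenness and increases none of the norms above. For $r\in\{\beta,1+\beta\}$ and $Q$ in the support of $\mu_\ell$,
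\begin{equation}\label{eq:moll}
\|g_\ell\|_{r+1}\leq C\ell^{-1}\|g\|_r,\qquad \|g\circ Q-g\|_r+\|g_\ell-g\|_r\leq C\ell\|g\|_{r+1}.
\end{equation}

\subsection{Inverting the Radon transform with weights}

The next lemma is an elementary form of the link between $R$ and the Fourier transform of homogeneous functions, for which see \cite{Koldobsky}.

\begin{lemma}\label{lem:P}
For $1\leq i,j\leq n$ there is a linear operator $P_{ij}$, bounded on $L^2(\Sp)$, on $C^\beta(\Sp)$ and on $C^{1,\beta}(\Sp)$, which preserves evenness and satisfies
\[
R(P_{ij}g)(\nu)=\nu_i\nu_j\,Rg(\nu).
\]
\end{lemma}

\begin{proof}
Let $H$ be $C^1$ and homogeneous of degree $2-n$ on $\R^n\setminus\{0\}$, and let $e\in\nu^\perp$. In the $(n-1)$-dimensional space $\nu^\perp$, the field $He$ has the same flux through all spheres centered at $0$. The divergence theorem on an annulus gives $\Av_{\Sp_\nu}\partial_eH=0$. Therefore $\Av_{\Sp_\nu}\partial_iH=\nu_i\Av_{\Sp_\nu}\partial_\nu H$.

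Now let $G$ be $C^2$ and homogeneous of degree $3-n$. Applying this identity to $\partial_jG$ and then to $\partial_\nu G$, we get $\Av_{\Sp_\nu}\partial_i\partial_jG=\nu_i\nu_j\Av_{\Sp_\nu}\partial_\nu^2G$. Taking the trace identifies the last mean value with that of $\Delta G$, so
\begin{equation}\label{eq:hom}
R(\partial_i\partial_jG)(\nu)=\nu_i\nu_j\,R(\Delta G)(\nu).
\end{equation}

Given $g$ with mean value $g_0$, let $\varphi$ be the solution with mean zero of $\Delta_{\Sp}\varphi-(n-3)\varphi=g-g_0$. Set $G(x)=|x|^{3-n}\varphi(x/|x|)$, so that $\Delta G=g-g_0$ on $\Sp$, and define
\[
P_{ij}g=\partial_i\partial_jG|_{\Sp}+g_0\big(\delta_{ij}-(n-1)x_ix_j\big).
\]
This operator preserves evenness, and it is bounded on the three spaces by the $H^2$ and Schauder estimates on $\Sp$. For $g\in C^\beta$ the required identity follows from \eqref{eq:hom} and from $R(x_ix_j)=(\delta_{ij}-\nu_i\nu_j)/(n-1)$. It extends to $L^2$ by density.
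\end{proof}

Fix $M\geq2$ such that all the $P_{ij}$ have norm at most $M^2/4$ on the three spaces, and let
\[
U=\{\nu\in\C^n:\ |\nu_i|<M\text{ for all }i\}.
\]
We call \emph{integrand} a bounded continuous function $G(x,\nu)$ on $\Sp\times U$ which is holomorphic and even in $\nu$, and real for real $\nu$. {\bf Every norm of an integrand is taken in $x$, with a supremum over $\nu\in U$.}

\begin{lemma}\label{lem:T}
For every integrand $G$ there is a unique even function $\T G\in L^2(\Sp)$ such that
\begin{equation}\label{eq:defT}
R(\T G)(\nu)=\Av_{x\in\Sp_\nu}G(x,\nu)\qquad\text{for a.e. }\nu\in\Sp .
\end{equation}
Moreover $\|\T G\|\leq2^n\|G\|$ for each of the norms $\|\cdot\|_{L^2}$, $\|\cdot\|_\beta$ and $\|\cdot\|_{1+\beta}$.
\end{lemma}

\begin{proof}
Uniqueness is the injectivity of $R$. Replacing $G$ by its even part in $x$ does not change the right-hand side of \eqref{eq:defT} and does not increase the norms, so we may assume that $G$ is even in $x$.

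Write $G=\sum_\gamma G_\gamma(x)\nu^\gamma$. Only multi-indices of even length occur, and Cauchy's formula gives $\|G_\gamma\|\leq M^{-|\gamma|}\|G\|$. Write each $\nu^\gamma$ as a product of $|\gamma|/2$ factors $\nu_i\nu_j$, and let $P_\gamma$ be the corresponding product of operators $P_{ij}$. Then $\|P_\gamma G_\gamma\|\leq2^{-|\gamma|}\|G\|$, and $\T G=\sum_\gamma P_\gamma G_\gamma$ has the stated properties.
\end{proof}

By uniqueness, $\T$ is linear, $\T G$ depends only on the mean values in \eqref{eq:defT}, and $\T g=g$ if $g$ is an even function of $x$ alone.

We say that a vector $X(x,\nu)$ of integrands, of class $C^1$ in $x$, is \emph{tangent} if it is orthogonal to $x$ and to $\nu$ whenever $\nu\in\Sp$ and $x\in\Sp_\nu$. We set
\[
\dv X=\sum_{k,l}(\delta_{kl}-\nu_k\nu_l)\nabla_kX_l .
\]
On $\Sp_\nu$, this is the divergence of the vector field $X(\cdot,\nu)$ on the closed manifold $\Sp_\nu$. Hence, for $X$ tangent and $h\in C^1(\Sp)$,
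\begin{equation}\label{eq:ibp}
\T(\dv X)=0,\qquad \T(X\cdot\nabla h)=-\T(h\dv X).
\end{equation}

\subsection{The equation}

Define, with the bilinear scalar product of $\C^n$,
\[
F(z,p,\nu)=e^{mz}\sqrt{1+p\cdot p-(\nu\cdot p)^2}.
\]
This function is holomorphic for $\nu$ near $\overline U$ and $(z,p)$ in a fixed ball centered at $0$. All the arguments $(z,p)$ used below lie in this ball, and we omit $\nu$ from the notation. If $\rho_K=e^u$, the area formula for radial graphs gives
\[
\sigma_K(\nu)=\mathcal H^{n-2}(S^{n-2})\,\Av_{\Sp_\nu}F(u,\nabla u).
\]
For $u$ even and small in $C^1$ we therefore set
\begin{equation}\label{eq:N}
\N(u)=\T F(u,\nabla u),\qquad\text{so that}\qquad\sigma_K=\mathcal H^{n-2}(S^{n-2})\,R\,\N(u).
\end{equation}
We shall use three properties.
\begin{itemize}
\item $\N(0)=1$, and $\N(u-s)=e^{-ms}\N(u)$ for a constant $s$.
\item $\N(u\circ Q)=\N(u)\circ Q$ for every rotation $Q$, by uniqueness in Lemma \ref{lem:T}.
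\item If $p(x)\perp x$, then
\begin{equation}\label{eq:tangent}
\partial_pF(z(x),p(x))=e^{mz}\,\frac{p-(\nu\cdot p)\nu}{\sqrt{1+p\cdot p-(\nu\cdot p)^2}}\qquad\text{is tangent.}
\end{equation}
\end{itemize}

\section{Uniqueness for smooth perturbations}\label{sect:rigid}

\begin{proof}[Proof of Theorem \ref{th:rigid}]
Take $\beta=1/2$ in the previous section. Let $u=\log\rho_K$, $v=\log\rho_L$, $h=u-v$ and $u_\theta=v+\theta h$. Then
\[
F(u,\nabla u)-F(v,\nabla v)=mh\int_0^1F(u_\theta,\nabla u_\theta)\,d\theta+X\cdot\nabla h,\qquad X=\int_0^1\partial_pF(u_\theta,\nabla u_\theta)\,d\theta .
\]
The field $X$ is tangent by \eqref{eq:tangent}. Since $\sigma_K=\sigma_L$, we have $\N(u)=\N(v)$, and \eqref{eq:ibp} gives
\[
0=mh+\T(hG),\qquad G=m\int_0^1\big(F(u_\theta,\nabla u_\theta)-1\big)\,d\theta-\dv X .
\]
We have $|G|\leq C\eps_*$ on $\Sp\times U$. By Lemma \ref{lem:T}, $m\|h\|_{L^2}\leq C\eps_*\|h\|_{L^2}$. Thus $h=0$ if $\eps_*$ is small.
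\end{proof}

\section{About the iteration step}\label{sect:stage}

We want to solve $\N(u)=f$. The next proposition starts from a function whose deficit $f-\N(u)$ is close to a constant $\delta>0$, and produces one whose deficit is close to a smaller constant $\delta'$.

\begin{proposition}\label{prop:stage}
There are $\eps_1\in(0,1)$ and $C$, depending only on $n$ and $\beta$, with the following property. Let $\delta>0$, $0\leq\delta'\leq\delta/10$ and $\Lambda,\mu\geq1$, and set
\[
\lambda_j=\mu^j\Lambda/\sqrt\delta,\qquad j=0,\dots,n .
\]
Let $u$ and $f$ be real even functions on $\Sp$ such that
\begin{gather}
\|u\|_{1+\beta}\leq\eps_1,\qquad\|u\|_{2+\beta}\leq\Lambda,\qquad\|f-\N(u)-\delta\|_\beta\leq\delta/10,\label{eq:H1}\\
1+\|f\|_{1+\beta}\leq\sqrt\delta\,\Lambda,\qquad\sqrt\delta\,\lambda_n^\beta\leq\eps_1 .\label{eq:H2}
\end{gather}
Then there is an even function $u^+\in C^{2,\beta}(\Sp)$ such that
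\begin{gather}
\|u^+-u\|_0\leq C\sqrt\delta/\Lambda,\qquad\|u^+-u\|_{k+\beta}\leq C\sqrt\delta\,\lambda_n^{k-1+\beta}\quad(k=1,2),\label{eq:C1}\\
\|f-\N(u^+)-\delta'\|_\beta\leq C\delta\lambda_n^{2\beta}/\mu .\label{eq:C2}
\end{gather}
\end{proposition}

\begin{proof}
Note that $\delta\leq\eps_1^2$, $\Lambda=\sqrt\delta\lambda_0$ and $\lambda_0\geq1$. All the maps that we compose with $F$ or its derivatives will have $C^\beta$ norm at most $C\eps_1$. So \eqref{eq:comp} and \eqref{eq:osc} apply, uniformly in $\nu\in U$, once $\eps_1$ is small.

\medskip
\noindent{\bf $\bullet$ Step 1: Mollification.}
Let $\ell=\kappa\sqrt\delta/\Lambda$, where $\kappa\in(0,1)$ is fixed below, and let $\ub=u_\ell$. Then $\ub$ satisfies the first two bounds of \eqref{eq:H1}, and
\begin{equation}\label{eq:ubar}
\|\ub-u\|_0\leq C\sqrt\delta/\Lambda,\qquad\|\ub-u\|_{1+\beta}\leq C\sqrt\delta,\qquad\|\ub-u\|_{2+\beta}\leq2\Lambda .
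\end{equation}
We claim that $D=f-\N(\ub)-\delta'$ satisfies
\begin{equation}\label{eq:D}
\|D-\delta\|_\beta\leq\delta/4,\qquad\|D\|_{1+\beta}\leq C\delta\lambda_0 .
\end{equation}

For $Q$ in the support of $\mu_\ell$, set $h_Q=u\circ Q-\ub$, $y=(\ub,\nabla\ub)$ and $y_Q=(h_Q,\nabla h_Q)$. By \eqref{eq:moll}, $\|y_Q\|_\beta\leq C\ell\Lambda$ and $\|y_Q\|_{1+\beta}\leq C\Lambda$. Since $\N$ commutes with rotations and $\int y_Q\,d\mu_\ell(Q)=0$, Taylor's formula gives
\[
\N(u)_\ell-\N(\ub)=\T\left(\int\!\!\int_0^1(1-\theta)\,F''(y+\theta y_Q)[y_Q,y_Q]\,d\theta\,d\mu_\ell(Q)\right),
\]
where $F''$ is the Hessian in $(z,p)$. Using Lemma \ref{lem:T}, \eqref{eq:comp} and $\ell\Lambda\leq1$, we obtain
\[
\|\N(u)_\ell-\N(\ub)\|_\beta\leq C\ell^2\Lambda^2=C\kappa^2\delta,\qquad\|\N(u)_\ell-\N(\ub)\|_{1+\beta}\leq C\ell\Lambda^2\leq C\delta\lambda_0 .
\]
Now write
\[
D=\big(f-\N(u)\big)_\ell+(f-f_\ell)+\big(\N(u)_\ell-\N(\ub)\big)-\delta' .
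\]
The first term is within $\delta/10$ of $\delta$ in $C^\beta$, and its $C^{1,\beta}$ norm is at most $C\delta/\ell=C\delta\lambda_0/\kappa$. By \eqref{eq:moll} and \eqref{eq:H2}, the second has $C^\beta$ norm at most $C\kappa\delta$ and $C^{1,\beta}$ norm at most $2\delta\lambda_0$. Fixing $\kappa=\kappa(n,\beta)$ small enough, we get \eqref{eq:D}.

\medskip
\noindent{\bf $\bullet$ Step 2: Choice of the amplitude.}
Let $\eta_j=\nabla x_j=e_j-x_jx$. For $t\in(\R/2\pi\mathbb Z)^n$, set $V(x,t)=\sum_j\sin t_j\,\eta_j(x)$. The function $a\mapsto\Av_tF(z,p+aV)$ is holomorphic and even near $0$. Hence
\[
\Av_tF(z,p+aV)=F(z,p)+a^2\,W(x,z,p,a^2),
\]
where $W$ is smooth for small $(z,p,a^2)$, and holomorphic and even in $\nu$. Expanding the square root,
\[
W_0:=W(x,0,0,0)=\frac14\sum_j\big(|\eta_j|^2-(\nu\cdot\eta_j)^2\big).
\]
For $x\in\Sp_\nu$ we have $\sum_j|\eta_j|^2=n-1$ and $\nu\cdot\eta_j=\nu_j$, so $W_0=m/4$ there. Thus $\T(bW_0)=b/c$ for every even function $b$, where $c=4/m$.

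We look for an even function $b>0$ with
\begin{equation}\label{eq:amp}
\T\big(b\,W(\cdot,\ub,\nabla\ub,b)\big)=D .
\end{equation}
This amounts to finding a fixed point of
\[
\Gamma(b)=cD-c\,\T\Big(b\,\big(W(\cdot,\ub,\nabla\ub,b)-W_0\big)\Big).
\]
Let $b,b'$ be even and within $c\delta/2$ of the constant $c\delta$ in $C^\beta$. By \eqref{eq:comp}, $\|W(\cdot,\ub,\nabla\ub,b)-W_0\|_\beta\leq C\eps_1$. Lemma \ref{lem:T} and \eqref{eq:D} then give
\begin{align*}
\|\Gamma(b)-c\delta\|_\beta&\leq c\delta/4+C\eps_1\delta,\\
\|\Gamma(b)-\Gamma(b')\|_\beta&\leq C\eps_1\|b-b'\|_\beta,\\
\|\Gamma(b)\|_{1+\beta}&\leq C\delta\lambda_0+C\eps_1\|b\|_{1+\beta}+C\delta\big(1+\Lambda+\|b\|_{1+\beta}\big).
\end{align*}
So, for $\eps_1$ small and $C_1=C_1(n,\beta)$ large, $\Gamma$ maps the set
\[
\{b\text{ even}:\ \|b-c\delta\|_\beta\leq c\delta/2,\ \ \|b\|_{1+\beta}\leq C_1\delta\lambda_0\}
\]
into itself and is a contraction for $\|\cdot\|_\beta$. This set is nonempty and closed in $C^\beta$, so it contains a solution $b$ of \eqref{eq:amp}.

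Let $a=\sqrt b$. Power series in the algebra $C^\beta$ give $\|a\|_\beta\leq C\sqrt\delta$ and $\|1/a\|_\beta\leq C/\sqrt\delta$. Since $\nabla a=\nabla b/(2a)$, it follows that $\|a\|_{1+\beta}\leq C\sqrt\delta\lambda_0$. Let $\at$ be the mollification of $a$ at scale $1/\lambda_1$. By \eqref{eq:moll},
\begin{equation}\label{eq:a}
\begin{gathered}
\|\at\|_\beta\leq C\sqrt\delta,\qquad\|\at\|_{1+\beta}\leq C\sqrt\delta\lambda_0,\qquad\|\at\|_{2+\beta}\leq C\sqrt\delta\lambda_1^2,\\
\|\at-a\|_\beta\leq C\sqrt\delta/\mu .
\end{gathered}
\end{equation}

\medskip
\noindent{\bf $\bullet$ Step 3: The oscillations.}
Define
\[
w=-\at\sum_{j=1}^n\frac{\cos(\lambda_jx_j)}{\lambda_j},\qquad u^+=\ub+w .
\]
The function $u^+$ is even. From \eqref{eq:a} and $\|\cos(\lambda_jx_j)\|_{k+\beta}\leq C\lambda_j^{k+\beta}$ we get
\begin{equation}\label{eq:w}
\|w\|_0\leq\frac{C\sqrt\delta}{\lambda_1},\qquad\|w\|_\beta\leq\frac{C\sqrt\delta\lambda_n^\beta}{\lambda_1},\qquad\|w\|_{k+\beta}\leq C\sqrt\delta\lambda_n^{k-1+\beta}\quad(k=1,2).
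\end{equation}
Together with \eqref{eq:ubar}, this proves \eqref{eq:C1}.

Set $q_0=0$ and $q_j=\at\sum_{i\leq j}\sin(\lambda_ix_i)\eta_i$. Then $\nabla w=q_n-\sum_j\lambda_j^{-1}\cos(\lambda_jx_j)\nabla\at$, and
\begin{equation}\label{eq:q}
\|q_j\|_\beta\leq C\sqrt\delta\lambda_n^\beta,\qquad\|q_j\|_{1+\beta}\leq C\sqrt\delta\lambda_j\lambda_n^\beta,\qquad\|\nabla w-q_n\|_\beta\leq C\sqrt\delta\lambda_n^\beta/\mu .
\end{equation}

\medskip
\noindent{\bf $\bullet$ Step 4: Splitting of the error.}
Let $X=\partial_pF(\ub,\nabla\ub)$ and, for small $q\in\R^n$,
\[
\Phi(q)=F(\ub,\nabla\ub+q)-F(\ub,\nabla\ub)-X\cdot q .
\]
Its gradient in $q$ is $\Phi'(q)=\partial_pF(\ub,\nabla\ub+q)-X$. By \eqref{eq:comp}, for maps $q,q'$ on $\Sp$,
\begin{equation}\label{eq:Phi}
\|\Phi(q)-\Phi(q')\|_\beta\leq C\big(\|q\|_\beta+\|q'\|_\beta\big)\|q-q'\|_\beta .
\end{equation}
As $V$ has mean zero in $t$, equation \eqref{eq:amp} reads $\T\big(\Av_t\Phi(aV)\big)=D$. Using $F(z+w,p)=e^{mw}F(z,p)$, we find
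\[
\N(u^+)-f+\delta'=\N(u^+)-\N(\ub)-D=E_1+\dots+E_5,
\]
where
\begin{align*}
E_1&=\T\big((e^{mw}-1)F(\ub,\nabla\ub+\nabla w)\big),&E_2&=\T(X\cdot\nabla w),\\
E_3&=\T\big(\Phi(\nabla w)-\Phi(q_n)\big),&E_4&=\T\big(\Av_t[\Phi(\at V)-\Phi(aV)]\big),\\
E_5&=\T\big(\Phi(q_n)-\Av_t\Phi(\at V)\big).
\end{align*}

\noindent\emph{Estimate of $E_1$ and $E_2$.} The field $X$ is tangent and $\|X\|_{1+\beta}\leq C\Lambda$. By \eqref{eq:ibp}, $E_2=-\T(w\dv X)$. Since $\Lambda/\lambda_1=\sqrt\delta/\mu$, Lemma \ref{lem:T} and \eqref{eq:w} give
\[
\|E_1\|_\beta+\|E_2\|_\beta\leq C\Lambda\|w\|_\beta\leq C\delta\lambda_n^\beta/\mu .
\]

\noindent\emph{Estimate of $E_3$ and $E_4$.} By \eqref{eq:Phi}, \eqref{eq:q} and \eqref{eq:a},
\[
\|E_3\|_\beta\leq C\delta\lambda_n^{2\beta}/\mu,\qquad\|E_4\|_\beta\leq C\delta/\mu .
\]

\medskip
\noindent{\bf $\bullet$ Step 5: Estimate of $E_5$.}
The integrand in $E_5$ may be of size $\delta$, so the gain has to come from its oscillation. We average one frequency at a time. For $0\leq j\leq n$, let
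\[
G_j=\Av_t\Phi\Big(q_j+\at\sum_{i>j}\sin t_i\,\eta_i\Big),\qquad\text{so that}\qquad E_5=\sum_{j=1}^n\T(G_j-G_{j-1}).
\]
Fix $j\geq1$ and put $r=q_{j-1}+\at\sum_{i>j}\sin t_i\,\eta_i$. For $\xi\in\R$ define
\[
H(x,\xi)=\Av_t\Phi(r+\at\sin\xi\;\eta_j),\qquad Y(x,\xi)=\sin\xi\;\Av_t\int_0^1\Phi'(r+\theta\at\sin\xi\;\eta_j)\,d\theta .
\]
Then
\[
G_j=H(x,\lambda_jx_j),\qquad G_{j-1}=\Av_\xi H(x,\xi),\qquad H(x,\xi)-H(x,0)=\at\,\eta_j\cdot Y(x,\xi).
\]
Let $Z(x,\xi)$ be the primitive in $\xi$ of $Y-\Av_\xi Y$ that vanishes at $\xi=0$. It is $2\pi$-periodic in $\xi$, and
\[
G_j-G_{j-1}=\at\,\eta_j\cdot\partial_\xi Z(x,\lambda_jx_j).
\]

By \eqref{eq:tangent}, the fields $Y(\cdot,\xi)$ and $Z(\cdot,\xi)$ are tangent. The field $\at\,Z(x,\lambda_jx_j)$ is therefore tangent too. For $x\in\Sp_\nu$, the chain rule and $\nu\cdot\partial_\xi Z=0$ give
\[
\dv\big(\at\,Z(x,\lambda_jx_j)\big)=\lambda_j(G_j-G_{j-1})+J_j,\qquad J_j=\Big[\dv\big(\at\,Z(\cdot,\xi)\big)\Big]_{\xi=\lambda_jx_j}.
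\]
By \eqref{eq:ibp}, we conclude that
\begin{equation}\label{eq:gain}
\T(G_j-G_{j-1})=-\lambda_j^{-1}\,\T J_j .
\end{equation}

It remains to bound $J_j$. By construction,
\[
Z(x,\xi)=\Psi_j(x,\xi,\ub,\nabla\ub,q_{j-1},\at),
\]
where $\Psi_j$ is a smooth function determined by $F$ alone and periodic in $\xi$. Since $\Phi'(0)=0$, the function $\Psi_j$ vanishes when its last two arguments do. It is thus a linear combination of the components of these two arguments, with smooth coefficients. By \eqref{eq:osc}, \eqref{eq:a} and \eqref{eq:q},
\[
\|Z(x,\lambda_jx_j)\|_\beta\leq C\lambda_n^\beta\big(\|q_{j-1}\|_\beta+\|\at\|_\beta\big)\leq C\sqrt\delta\lambda_n^{2\beta}.
\]
In the same way, the gradient of $Z$ at fixed $\xi$ satisfies
\[
\|(\nabla Z)(x,\lambda_jx_j)\|_\beta\leq C\lambda_n^\beta\big(\Lambda+\|q_{j-1}\|_{1+\beta}+\|\at\|_{1+\beta}\big)\leq C\sqrt\delta\,\lambda_{j-1}\lambda_n^{2\beta}.
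\]
Using \eqref{eq:a} once more, we get $\|J_j\|_\beta\leq C\delta\lambda_{j-1}\lambda_n^{2\beta}$. As $\lambda_j=\mu\lambda_{j-1}$, identity \eqref{eq:gain} and Lemma \ref{lem:T} give $\|E_5\|_\beta\leq C\delta\lambda_n^{2\beta}/\mu$. This proves \eqref{eq:C2}.
\end{proof}

\section{Counterexamples of class $C^{1,\alpha}$}\label{sect:counter}

\subsection{Proof of Theorem \ref{th:flex}}

\noindent{\bf Step 1: Choice of the exponents.}
For $\tau>0$, set
\[
p=n+(n+1)\tau,\qquad\gamma=p+\tfrac12+n(\tau+\tau^2).
\]
As $\tau\to0$, $\gamma$ tends to $n+\frac12$. Since $\alpha<1/(2n+1)$, we can fix $\tau$ so that $\alpha\gamma<\frac12$. We then fix
\[
\beta=\min\{\alpha,\ \tau^2/(4\gamma)\}
\]
and let $\eps_1$ be given by Proposition \ref{prop:stage}.

\medskip
\noindent{\bf Step 2: The first function.}
Let $v=\log\rho_L$ and $f=\N(v)$. Since $v\in C^{2,\beta}$, we have $f\in C^{1,\beta}$ by Lemma \ref{lem:T}. The same lemma and \eqref{eq:comp} give $\|f-1\|_\beta\leq C\|v\|_{1+\beta}$. We choose $\eps_0$ so that $\|v\|_{1+\alpha}\leq\eps_0$ implies
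\[
\|v\|_{1+\beta}\leq\eps_1/2,\qquad\|f-1\|_\beta\leq1/10 .
\]
For small $s>0$, let $u_0=v-s$ and $\delta_0=1-e^{-ms}$. Then $f-\N(u_0)=\delta_0f$, so
\[
\|f-\N(u_0)-\delta_0\|_\beta\leq\delta_0/10 .
\]

\medskip
\noindent{\bf Step 3: The iteration.}
Let $\delta_{k+1}=\delta_k^{1+\tau}$. We claim that, for $s$ small enough, there are even functions $u_k$ such that for all $k\geq0$
\begin{equation}\label{eq:ind}
\|u_k\|_{1+\beta}\leq\eps_1,\qquad\|u_k\|_{2+\beta}\leq\delta_k^{-p},\qquad\|f-\N(u_k)-\delta_k\|_\beta\leq\delta_k/10 .
\end{equation}
The smallness conditions on $s$ below may depend on $L$, but not on $k$.

For $k=0$, \eqref{eq:ind} holds by Step 2. Given $u_0,\dots,u_k$, we apply Proposition \ref{prop:stage} to $u_k$ with
\[
\delta=\delta_k,\qquad\delta'=\delta_{k+1},\qquad\Lambda=\delta_k^{-p},\qquad\mu=\delta_k^{-\tau-\tau^2},
\]
for which $\lambda_n=\delta_k^{-\gamma}$. Since $p>\frac12$ and $\beta\gamma<\frac12$, both \eqref{eq:H2} and $\delta'\leq\delta/10$ hold for small $s$. We call $u_{k+1}$ the resulting function and check the three bounds in \eqref{eq:ind}.
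\begin{itemize}
\item By \eqref{eq:C1},
\[
\|u_{k+1}\|_{1+\beta}\leq\frac{\eps_1}2+s+C\sum_{i\geq0}\delta_i^{1/2-\beta\gamma}\leq\eps_1,
\]
because the sum tends to $0$ with $s$.
\item We have
\[
\gamma(1+\beta)-\tfrac12\leq p+n\tau+\big(n+\tfrac14\big)\tau^2=p(1+\tau)-\tfrac34\tau^2 .
\]
Hence \eqref{eq:C1} gives
\[
\|u_{k+1}\|_{2+\beta}\leq\big(\delta_k^{p\tau}+C\delta_k^{3\tau^2/4}\big)\,\delta_{k+1}^{-p}\leq\delta_{k+1}^{-p}.
\]
\item By \eqref{eq:C2},
\[
\|f-\N(u_{k+1})-\delta_{k+1}\|_\beta\leq C\delta_k^{1+\tau+\tau^2-2\beta\gamma}\leq C\delta_k^{\tau^2/2}\,\delta_{k+1}\leq\delta_{k+1}/10 .
\]
\end{itemize}
This proves the claim.

\medskip
\noindent{\bf Step 4: The limit.}
Since $\beta\leq\alpha<1$, we can interpolate between the cases $k=1$ and $k=2$ of \eqref{eq:C1}. We obtain
\[
\|u_{k+1}-u_k\|_{1+\alpha}\leq C\delta_k^{1/2-\alpha\gamma},\qquad\|u_{k+1}-u_k\|_0\leq C\delta_k^{p+1/2}\leq C\delta_k^2 .
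\]
So $(u_k)$ converges in $C^{1,\alpha}$ to an even function $u$. We have $\|u-v\|_{1+\alpha}\to0$ as $s\to0$, and
\[
\|u-v+s\|_0\leq C\delta_0^2\leq Cs^2 .
\]
By \eqref{eq:comp} and Lemma \ref{lem:T}, $\N(u_k)\to\N(u)$ in $C^\beta$. Then \eqref{eq:ind} gives $\N(u)=f=\N(v)$. By \eqref{eq:N}, the star body $K_s$ with radial function $e^u$ satisfies $\sigma_{K_s}=\sigma_L$. \qed

\subsection{Consequences and proof of Theorem \ref{th:ball}}

\begin{corollary}\label{cor:cons}
In the setting of Theorem \ref{th:flex}, for $s$ small enough:
\begin{description}
\item[(i)] $K_s$ lies in the interior of $L$, and $|K_s|=e^{-ns+O(s^2)}|L|$. In particular, infinitely many bodies with pairwise different volumes have the same section data as $L$.
\item[(ii)] No central hyperplane section of $K_s$ is convex.
\end{description}
\end{corollary}

\begin{proof}
The estimate on $\log\rho_{K_s}$ gives (i), and also $K_s\subset e^{-s/2}L$ for small $s$.

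Suppose that $K_s\cap\nu^\perp$ is convex. The nearest point projection onto this set is $1$-Lipschitz. It maps $e^{-s/2}\partial L\cap\nu^\perp$ onto $\partial K_s\cap\nu^\perp$, because every outer normal ray of the convex set meets the former hypersurface. Hence $\sigma_{K_s}(\nu)\leq e^{-ms/2}\sigma_L(\nu)$, which contradicts $\sigma_{K_s}=\sigma_L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:ball}]
Apply Theorem \ref{th:flex} with $L$ the unit ball. For $s$ small, $K_s$ has the required section data and $\|\rho_{K_s}-1\|_{1+\alpha}\leq\eps$. By Corollary \ref{cor:cons}, it is not a ball.
\end{proof}

\begin{remark}
Theorems \ref{th:flex} and \ref{th:rigid} leave two questions open. We do not know whether $K\mapsto\sigma_K$ is injective in a $C^{1,\alpha}$-neighborhood of the ball for some $\alpha<1$. We also do not know whether every symmetric $C^2$ star body with constant $\sigma_K$ is a ball.
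\end{remark}

\end{document}
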